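\documentclass[11pt]{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\IE}{\mathbb E}\newcommand{\IR}{\mathbb R}\newcommand{\IS}{\mathbb S}
\newcommand{\IT}{\mathbb T}\newcommand{\IZ}{\mathbb Z}
\newcommand{\CH}{\mathcal H}\newcommand{\CC}{\mathcal C}\newcommand{\CD}{\mathcal D}
\newcommand{\CP}{\mathcal P}\newcommand{\CS}{\mathcal S}
\newcommand{\sT}{\mathsf T}\newcommand{\ba}{\mathbf a}\newcommand{\drm}{\mathrm d}
\newcommand{\eps}{\varepsilon}\newcommand{\one}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}

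\title{\bfseries White noise improves Strichartz inequalities on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On the two-dimensional sphere, the $L^4$ Strichartz inequality for the free Schrödinger group loses $\frac18$ of a derivative, and the cubic equation is uniformly well-posed in $\CH^s$ for $s>\frac14$ but not for $s<\frac14$. We prove that a time-independent white noise potential almost surely lowers these exponents to $\frac1{16}$ and $\frac18$, for all initial data simultaneously. Both new exponents are optimal.
\end{abstract}

{\footnotesize\textbf{MSC 2020 --} 35Q55; 60H25; 35J10; 60B20}

\tableofcontents

\section*{Introduction}

The Anderson Hamiltonian is the random operator
$$
H=-\Delta+\xi
$$
where $\xi$ is a spatial white noise. From dimension two on, its definition requires a renormalisation. This was carried out on tori by Allez and Chouk \cite{AC}, Gubinelli, Ugurcan and Zachhuber \cite{GUZ} and Labbé \cite{Lab}, and on compact surfaces by Mouzard \cite{Mou}. The study of the cubic equation
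\begin{equation}\label{NLS}\tag{NLS}
i\partial_tu+Hu=\pm|u|^2u
\end{equation}
began with Debussche and Weber \cite{DW}. After the work of Zachhuber \cite{Zac} on the torus, Mouzard and Zachhuber \cite{MZ} proved that on any closed surface $e^{itH}$ satisfies the Strichartz inequalities of Burq, Gérard and Tzvetkov \cite{BGT2}, with an arbitrarily small extra loss. They obtained in particular an $L^4$ bound with a loss of $\frac14+\eps$ derivatives, and local well-posedness of \eqref{NLS} in the Sobolev space $\CH^s$ for $\frac12<s<1$. See \cite{MZ2} for the full space and for an account of later developments. In these works the noise is an obstacle, and the aim is to recover what is known without it.

This leaves open the actual effect of the noise on dispersion. The sphere is the natural test case, since the deterministic picture there is sharp. The $L^4$ inequality for $e^{it\Delta}$ loses $\frac18$ of a derivative \cite{BGT2}; Huang and Sogge \cite{HS} found the optimal loss in every $L^q$. The cubic equation has a smooth local flow on $\CH^s$ for $s>\frac14$ \cite{BGT3}, and its flow is not uniformly continuous for $0\le s<\frac14$ \cite{BGT1,Ban}. For random initial data one can go below $\frac14$, see Burq, Camps, Sun and Tzvetkov \cite{BCST}. We show that the noise divides both exponents by two.

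\begin{theorem*}
Let $H$ be the Anderson Hamiltonian on $\IS^2$. The following holds almost surely.
\begin{itemize}
\item The inequality $\|e^{itH}u\|_{L^4([0,1]\times\IS^2)}\lesssim\|u\|_{\CH^s}$ is true for $s>\frac1{16}$ and false for $s<\frac1{16}$.
\item Equation \eqref{NLS} is locally well-posed in $\CH^s$ for $\frac18<s<1$, with a real analytic flow. For $0\le s<\frac18$, it has no flow of class $C^3$ at the origin.
\end{itemize}
\end{theorem*}

The precise statements are Theorems \ref{thm:str}, \ref{thm:lwp} and \ref{thm:opt}. The initial data are arbitrary and may depend on the noise. To our knowledge, this is the first time-independent noise shown to lower the well-posedness threshold of a nonlinear Schrödinger equation. Roughness is essential, since by Duhamel's formula a bounded potential does not change the $L^4$ exponent. We do not treat the endpoints or other surfaces.

The exponents can be understood as follows. The deterministic loss comes from spherical harmonics of degree $N$ which stay forever within distance $N^{-1/2}$ of the equator. The noise acts on harmonics of degree $N$ as a random matrix of norm about $N^{1/2}$, so it should scatter such a beam in time $N^{-1/2}$. During that time, a superposition of $N^{1/4}$ consecutive beams remains in a moving set of area $N^{-3/4}$. Its $L^4$ norm is then at least $(N^{3/4}N^{-1/2})^{1/4}=N^{1/16}$. The difficulty lies in the upper bound. The evolution is unitary and the datum is chosen after the noise, so one has to rule out data which refocus many times.

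The main probabilistic step is Theorem \ref{thm:cluster}: in a given degree, \emph{every} solution is the sum of a part which is spread over all wave packets and a part whose time-averaged mass is about $N^{-1/2}$. Its proof uses the random characteristics of von Soosten and Warzel \cite{SW}, Pisier's Gaussian inequality \cite{Pis}, and the entropy argument of Rudelson and Vershynin \cite{RV}. We also use the intrinsic freeness theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}. Matrix concentration and self-consistent equations were applied to the lattice Anderson model by Black, Drogin and Hernández \cite{BDH}. The different degrees are then combined by the decoupling theorem of Bourgain and Demeter \cite{BD}, and by a velocity averaging argument in the spirit of \cite{GLPS}.

\bigskip

\noindent\textbf{Organisation of the paper.} \textit{The first section} collects the tools and reduces $H$ to a direct sum of random matrices. \textit{The second section} studies one of these matrices. \textit{The last section} proves the linear and bilinear Strichartz inequalities, solves \eqref{NLS} and shows that the exponents are optimal.

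\section{Preliminaries}

\subsection{Spherical harmonics}

We equip $\IS^2$ with its uniform probability measure, and $\xi$ is the real white noise for this measure. Multiplying $\xi$ by a nonzero constant only changes the constants below. The symbol $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm. The exponent $\eps>0$ is arbitrarily small and may change from line to line.

Let $L=-\Delta$, let $E_k$ be its eigenspace for $\lambda_k=k(k+1)$, of dimension $n=2k+1$, and let $\Pi_k$ be the projector on $E_k$. Set $P_{\le K}=\sum_{k\le K}\Pi_k$. We write $f\cdot g=\int fg$ for the bilinear pairing. For $x\in\IS^2$, let $e_x\in E_k$ be the real unit vector such that $f(x)=\sqrt n\,e_x\cdot f$ on $E_k$. Sogge's bounds, see (1.4) and (4.1) in \cite{Sog}, state that
\begin{equation}\label{sogge}
\|f\|_{L^4}^4\lesssim n^{1/2}\|f\|^4,\qquad\|f\|_{L^2(B(x,r))}^2\lesssim r\|f\|^2\qquad(f\in E_k,\ r\ge n^{-1}).
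\end{equation}
The supremum of a polynomial of degree $O(n)$ is comparable to its maximum on a fixed set of $O(n^2)$ points. We use this in union bounds without further mention. Let $\pi$ be the projector on functions of mean zero, and $\CP$ the Markov operator with kernel $e_x(y)^2$.

\begin{lemma}\label{lem:sph}
For $f\in E_k$, we have $\|e_xf\|^2\lesssim\|f\|^2\log n$. Moreover $\|\CP\pi\|\le1-c$ with $c>0$ independent of $k$.
\end{lemma}

\begin{proof}
Bernstein's bound on the Legendre polynomials $p_k$ gives $e_x(y)^2\lesssim\min(n,1/\sin d(x,y))$. The first claim follows from \eqref{sogge} on dyadic annuli around $\pm x$. The eigenvalue of $\CP$ on $E_\ell$ is $\int p_\ell\,\drm\nu$, where $\nu=\frac n2p_k(t)^2\drm t$ is a probability measure with density $O((1-t^2)^{-1/2})$. Thus $\nu([-t_0,t_0])\ge\frac12$ for a fixed $t_0<1$, while $\sup_{\ell\ge1,|t|\le t_0}|p_\ell(t)|<1$.
\end{proof}

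\subsection{Basics on Gaussian matrices}

An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-D})$ for every $D$. We write $Y\prec Z$ if $Y\le n^\eps Z$ with overwhelming probability for every $\eps>0$. We use three known results, for matrices of dimension at most $n^C$.

\medskip\noindent\textbf{Martingale inequality} \cite{BGM}. Let $M_s=\sum_i\int_0^sZ_i\,\drm B_i$ with independent Brownian motions $B_i$ and adapted matrices $Z_i$, and let $v$ be deterministic. With overwhelming probability,
\begin{equation}\label{mart}
\int_0^s\Big(\Big\|\sum_iZ_iZ_i^*\Big\|+\Big\|\sum_iZ_i^*Z_i\Big\|\Big)\le v\quad\Longrightarrow\quad\sup_{r\le s}\|M_r\|\lesssim\sqrt v\log n.
\end{equation}
For constant $Z_i$ this is a form of the noncommutative Khintchine inequality.

\medskip\noindent\textbf{Pisier's inequality} \cite{Pis}. If $\gamma,\gamma'$ are independent standard Gaussian vectors and $F$ is smooth and Lipschitz with values in a seminormed space, then for $p\ge1$
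\begin{equation}\label{pisier}
\IE\|F(\gamma)-\IE F(\gamma)\|^p\le2^p\,\IE\|DF(\gamma)\gamma'\|^p.
\end{equation}

\noindent\textbf{Intrinsic freeness} \cite[Theorem 2.1]{BBH}. Let $Y=A_0+\sum\gamma_iA_i$ with self-adjoint $A_i$, and $Y_{\rm free}=A_0\otimes1+\sum A_i\otimes s_i$ with a free semicircular family $(s_i)$. Let $\varsigma^2=\|\sum_{i\ge1} A_i^2\|$ and let $v^2$ be the norm of the covariance matrix of the entries of $Y$. With overwhelming probability, the spectrum of $Y$ lies within distance $C\sqrt{v\varsigma}\log n$ of that of $Y_{\rm free}$. Recall also that $\|Y_{\rm free}\|\le2\varsigma$ if $A_0=0$.

\subsection{The Anderson Hamiltonian and its clusters}

Constants in almost sure bounds may depend on the noise. Let $\xi_h=e^{-hL}\xi$ for dyadic $h\le1$. Since $\IE[\Pi_j\xi\Pi_l\xi\Pi_j]=(2l+1)\Pi_j$, the bound \eqref{mart}, Gaussian tails and the Borel--Cantelli lemma give almost surely
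\begin{equation}\label{blocks}
\|\Pi_j\xi\Pi_l\|\lesssim(1+j+l)^{1/2+\eps},\qquad\|P_{\le K}\xi\|_{L^\infty}\lesssim K^{1+\eps}.
\end{equation}
These bounds hold uniformly for $\xi_h$, which is an average of rotations of $\xi$.

The operator $H$ is the norm resolvent limit of $H_h=L+\xi_h+c_h$, with constants $c_h=O(1+|\log h|)$. Adding a constant to $H$ only multiplies solutions by a phase, so we include in $c_h$ a random constant such that $H,H_h\ge1$. From \cite[Section 1.3]{MZ} we take
\begin{equation}\label{domain}
\|H^{s/2}f\|\simeq\|f\|_{\CH^s}\quad(|s|<1),\qquad\|f\|_{\CC^{1/2}}\lesssim\|Hf\|.
\end{equation}
We also use that, for some $a>0$ and uniformly in $h$,
\begin{equation}\label{rate}
\|H_h^{-1}-H^{-1}\|\lesssim h^a,\qquad\|f\|_{\CH^{1-\eps}}\lesssim\|H_h^{1/2}f\|.
\end{equation}
This is a standard consequence of the exponential transform \cite{DW,MO}, which we recall. Let $Y_h=-L^{-1}\pi\xi_h$, let $c_h=\IE|\nabla Y_h|^2$ up to the shift, and let $Z_h=|\nabla Y_h|^2-c_h-\int\xi$. The form of $H_h$ at $e^{Y_h}v$ is $\int e^{2Y_h}(|\nabla v|^2-Z_h|v|^2)$. By heat kernel bounds, the covariance of $\nabla Y_h$ is $O(1+|\log d(x,y)|)$ and that of $\nabla(Y_h-Y_{h/2})$ is $O(h^\eps d(x,y)^{-2\eps})$. Wick's formula and hypercontractivity then show that $(Y_h,Z_h)$ converges almost surely in $\CC^{1-\eps}\times\CC^{-\eps}$ at a polynomial rate. The forms thus converge in norm on $\CH^1$ at a polynomial rate and are uniformly coercive, which gives \eqref{rate}.

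For $k\ge1$ and dyadic $N\ge1$, define
$$
Q_k=\one_{[k^2,(k+1)^2)}(H),\qquad\Delta_N=\sum_{N\le k<2N}Q_k,\qquad U_N=\sum_{N\le k<2N}\Pi_kQ_k,
$$
$$
W_k=\Pi_k\xi\Pi_k,\qquad D=\bigoplus_k(\lambda_k+W_k).
$$
The next Proposition says that $U_N$ almost conjugates $H$ to $D$.

\begin{proposition}\label{prop:red}
Almost surely, for all $N$ and $K\ge4N$,
\begin{gather}
\|P_{\le N/2}\Delta_N\|\lesssim N^{\eps-1},\qquad\|(1-P_{\le K})\Delta_N\|\lesssim K^{\eps-1},\label{tails}\\
\|U_NH-DU_N\|\lesssim N^\eps,\qquad\|\Delta_N-U_N\|\lesssim N^{\eps-1/2},\qquad\|\Delta_N-U_N\|_{L^2\to\CH^{1/2}}\lesssim N^\eps.\label{conj}
\end{gather}
\end{proposition}

\begin{proof}
Let $Q$ be a spectral projector of $H$ on energies $O(R^2)$. Take $h\simeq R^{-C_0}$ with $C_0$ large and set $\widetilde Q=H_h^{-1}HQ$. By \eqref{rate},
\begin{equation}\label{sylv}
\|\widetilde Q-Q\|\lesssim R^{-20},\qquad\|\widetilde Q\|_{L^2\to\CH^{1-\eps}}\lesssim R,\qquad L\widetilde Q-\widetilde QH=-(\xi_h+c_h)\widetilde Q+O(R^{-10}).
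\end{equation}
Both $\|\xi_h\|_{L^\infty}$ and $\|L\widetilde Q\|$ are bounded by powers of $R$. Hence the components of $\widetilde Q$ of degree above $R^{C_1}$ are negligible if $C_1$ is large.

We use that $\|Y\|\le\delta^{-1}\|AY-YB\|$ when the self-adjoint operators $A$ and $B$ have their spectra in two intervals at distance $\delta$. Take $Q=\Delta_N$, and either $P=P_{\le N/2}$ with $R=N$, or $P=P_{\le2K}-P_{\le K}$ with $R=K$. Between two functions of degree at most $K'$, only $P_{\le2K'}\xi_h$ contributes. Splitting $\widetilde Q$ into degrees at most $R$ and dyadic degrees $K'\in[R,R^{C_1}]$, we get from \eqref{blocks} and \eqref{sylv}
$$
\|P\xi_h\widetilde Q\|\lesssim R^{1+\eps}+\sum_{K'}K'^{1+\eps}RK'^{\eps-1}\lesssim R^{1+\eps}.
$$
The two spectra are at distance $\gtrsim R^2$, so $\|P\widetilde Q\|\lesssim R^{\eps-1}$. This proves \eqref{tails}.

Now take $Q=Q_k$ and $R=k$. With sums restricted to $l\le k^{C_1}$, set
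$$
a_l=\|\Pi_l\widetilde Q\|,\qquad\beta=1+\sum_{l\ne k}a_l,\qquad\alpha=\sum_{l\ne k}(l+k)^{1/2}a_l.
$$
The same argument gives $|j-k|(j+k)a_j\lesssim k^\eps\big((j+k)^{1/2}\beta+\alpha\big)$ for $j\ne k$, $j\le k^{C_1}$. Summing over $j$,
$$
\beta-1\lesssim k^\eps(k^{-1/2}\beta+k^{-1}\alpha),\qquad\alpha\lesssim k^\eps(\beta+k^{-1/2}\alpha).
$$
Thus $\beta\lesssim1$, $\alpha\lesssim k^\eps$ and $\|\Pi_jQ_k\|\lesssim k^{\eps-1/2}|j-k|^{-1}$ for $j\le4k$, $j\neq k$. Schur's test and \eqref{tails} give the last two bounds in \eqref{conj}. Finally
$$
\Pi_kQ_kH=\Pi_kH_h\widetilde Q=(\lambda_k+c_h+\Pi_k\xi_h\Pi_k)\Pi_k\widetilde Q+O(k^\eps)=(\lambda_k+W_k)\Pi_kQ_k+O(k^\eps),
$$
since $\Pi_k(\xi-\xi_h)\Pi_k=O(hk^C)$. The errors for different $k$ have orthogonal ranges and act on orthogonal subspaces, which gives the first bound.
\end{proof}

\section{White noise on a space of spherical harmonics}

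In this section $k$ is large, $E=E_k$ and $X=n^{-1/2}W_k$. For a function $V$ and an operator $B$ on $E$, set
$$
\sT(V)=\Pi_kV\Pi_k,\qquad B_{xy}=e_x\cdot Be_y,\qquad\langle B\rangle=\frac1n\operatorname{tr}B=\int B_{xx}\drm x.
$$
Then $f\cdot Xg=n^{-1/2}\int fg\,\xi$ and
$$
\CS(B):=\IE[XBX]=\sT(x\mapsto B_{xx}),\qquad\CS(1)=1,\qquad\CS(\sT(V))=\sT(\CP V).
$$
The entries of $X$ are strongly correlated. Our goal is the following result, in which $A$ will be a wave packet transform.

\begin{theorem}\label{thm:cluster}
Let $A:E\to\ell^2(\Omega)$ be deterministic with $\|A\|\lesssim1$ and $|\Omega|\lesssim n$, and let $\eps>0$. With overwhelming probability, for every $g\in E$ there is a decomposition $Ae^{itW_k}g=a(t)+b(t)$ such that
$$
\|a\|_{L^2([0,1],\ell^2)}+\|b\|_{L^4([0,1],\ell^4)}\le n^{\eps-1/4}\|g\|.
$$
\end{theorem}

\subsection{Equidistribution}

Write $X=\sum\gamma_iA_i$. Realising the semicircular family with creation operators on Fock space, we have $X_{\rm free}=\ba+\ba^*$ where $\ba^*B\ba=\CS(B)$ for every operator $B$ on $E$. In particular $\ba$ is an isometry.

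\begin{lemma}\label{lem:free}
Let $A_0$ be a deterministic self-adjoint operator on $\mathbb C^2\otimes E$, and $\mathsf s$ a self-adjoint $2\times2$ matrix of norm one. With overwhelming probability, the spectrum of $A_0+\mathsf s\otimes X$ lies within $n^{-1/40}$ of that of $A_0+\mathsf s\otimes X_{\rm free}$. In particular $\|X\|\le3$.
\end{lemma}

\begin{proof}
Split the noise at degree $n^{1/4}$. Since $\sT(V)^2\le\sT(V^2)$, the low part has $\varsigma^2\lesssim n^{-1/2}$. Its norm is therefore $O(n^{-1/4}\log n)$ in both models. Since $\|\sT(V)\|_{\rm HS}^2=n\langle V,\CP V\rangle$, the parameter $v^2$ of the high part is bounded by twice the largest eigenvalue of $\CP$ in degree $\ell>n^{1/4}$. That eigenvalue has multiplicity at least $2\ell+1$, and $\|\CP\|_{\rm HS}^2\lesssim\log n$ by Lemma \ref{lem:sph}. Hence $v^4\lesssim n^{-1/4}\log n$, and intrinsic freeness concludes.
\end{proof}

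The next bound will allow us to avoid any loss in the high frequency in the bilinear inequality.

\begin{proposition}\label{prop:eq}
Let $V$ be real and deterministic, with $\int V=0$ and $\|V\|_{L^\infty}\le1$. With overwhelming probability, $\|\one_I(X)\sT(V)\one_I(X)\|\le n^{-1/300}$ for every interval $I$ of length at most $n^{-1/100}$.
\end{proposition}

\begin{proof}
We begin with the free model. Let $|\lambda|\le3$, let $\psi$ be a vector and $r=(X_{\rm free}-\lambda)\psi$. Set $p=1-\ba\ba^*$, $\psi_j=p\ba^{*j}\psi$, $r_j=p\ba^{*j}r$ and $\psi_{-1}=0$. Then
$$
\psi_{j+1}+\psi_{j-1}-\lambda\psi_j=r_j,\qquad\sum\|\psi_j\|^2\le\|\psi\|^2,\qquad\sum\|r_j\|^2\le\|r\|^2.
$$
Expand this recursion in the functions $\sin((j+1)\alpha)$, which are bounded by $(j+1)|\sin\alpha|$. The integral of $\sin^2\alpha/((2\cos\alpha-\lambda)^2+e^2)$ over a period is $O(1/e)$. The Cauchy--Schwarz inequality thus gives $\|\psi_j\|^2\lesssim(j+1)^2(\|r\|^2+e^2\|\psi\|^2)/e$ for all $e>0$, that is
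$$
\|\psi_j\|^2\lesssim(j+1)^2\|r\|\|\psi\|.
$$
Let $T_j=\sT(\CP^jV)$, so that $\ba^*T_j\ba=T_{j+1}$ and $\|T_j\|\lesssim(1-c)^j\log n$ by Lemma \ref{lem:sph}. For any vector $\phi$, we have $|\langle\phi,T_j\phi\rangle-\langle\ba^*\phi,T_{j+1}\ba^*\phi\rangle|\le2\|T_j\|\|p\phi\|\|\phi\|$. Taking $\phi=\ba^{*j}\psi$ and summing over $j$,
$$
|\langle\psi,T_0\psi\rangle|\lesssim\|r\|^{1/2}\|\psi\|^{3/2}\log n.
$$
With $h=n^{-1/50}$ and $B=\pm c\,h^{3/4}T_0/\log n$ for a small $c$, Young's inequality gives $B\le h+(X_{\rm free}-\lambda)^2$. For $t\in[2h,2]$, consider
$$
\begin{pmatrix}t-B&X-\lambda\\X-\lambda&-1\end{pmatrix}.
$$
By Schur's complement formula, its free version has an inverse of norm $O(1/h)$. By Lemma \ref{lem:free} and a net in $(t,\lambda)$, the matrix itself is invertible for all these $(t,\lambda)$ with overwhelming probability. So $B-(X-\lambda)^2$ has no eigenvalue in $[2h,2]$. As $\|B\|\le1$, we get $B\le2h+(X-\lambda)^2$. Taking $\lambda\in I$ bounds the norm in the statement by $Ch^{1/4}\log n$.
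\end{proof}

\subsection{The local semicircle law}

For $\Im z>0$, let $m=m(z)$ be the solution of $z=-m-1/m$ with $\Im m>0$, so that $|m|<1$. Set
$$
\sigma(z)=\frac{\Im m}{\Im z},\qquad G(z)=(X-z)^{-1},\qquad G^\circ=G-\langle G\rangle.
$$
Fix a small $\delta>0$, let $\eta_0=n^{\delta-1/2}$, and consider the domains
$$
\CD_C=\{|z|\le C,\ \Im z\ge\eta_0/C\},\qquad\CD'_C=\CD_C\cap\{\Im m\ge\sqrt{\eta_0}/C\}.
$$
On $\CD_C$ we have $1\lesssim\sigma\le1/\Im z$.

\begin{proposition}\label{prop:ll}
Uniformly on $\CD_C$, we have $\sup_x|G_{xx}-m|\prec n^{-\delta}\Im m$. For deterministic $f\in E$ with $\|f\|\le1$, we have $\|G^\circ f\|_{L^\infty}\prec\sigma^{1/2}$ uniformly on $\CD'_C$.
\end{proposition}

The noise is diagonal in space, so the fluctuations of $G_{xy}$ are governed by $L^4$ norms, which the Ward identity $G^*G=\Im G/\Im z$ does not control. We bound them by propagating the spectral gap of $\CP$.

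\begin{proof}
Fix $z\in\CD_C$ and $m=m(z)$. Replace $\xi$ by a cylindrical Brownian motion $(\xi_s)_{s\le1}$, which gives matrices $X_s$ with $X_1=X$. Set
\begin{equation}\label{char}
z_s=z+(1-s)m,\qquad\eta_s=\Im z_s,\qquad\sigma_s=\Im m/\eta_s.
\end{equation}
Then $\sigma_s'=\sigma_s^2$, $\sigma_0=|m|^2\simeq1$ and $\int_0^1\sigma_s\drm s\lesssim\log n$. Let $G_s=(X_s-\zeta_s)^{-1}$, where $\zeta_0=z_0$ and $\zeta_s'=-\langle G_s\rangle$. Then $G_0=m$, and Itô's formula gives
$$
\drm G=-G\,\drm X\,G+G\sT(d)G\,\drm s,\qquad d(x):=G_{xx}-\langle G\rangle.
$$
For $g_x=Ge_x$, that is $g_x(y)=\sqrt n\,G_{xy}=g_y(x)$, this reads
\begin{equation}\label{sde}
\drm g_x(y)=-\int g_xg_y\,\drm\xi_s+\big(G\sT(d)g_x\big)(y)\,\drm s,\qquad\big(G\sT(d)g_x\big)(y)=\sqrt n\int g_xg_yd.
\end{equation}
Let $0<\kappa<\delta/10$ and $\vartheta=n^{\kappa-\delta}\log n$. We stop the process when $\sup_x\|g_x-me_x\|_{L^\infty}$ reaches $n^\kappa\sigma_s^{1/2}$. Until then,
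$$
|G_{xx}-m|\le n^{\kappa-1/2}\sigma_s^{1/2}\lesssim\vartheta\Im m,\qquad|\zeta_s-z_s|\lesssim n^{\kappa-1/2}\log n\lesssim\vartheta\eta_s.
$$
The Ward identity and Lemma \ref{lem:sph} therefore give
\begin{equation}\label{apriori}
\|g_x\|^2\le(1+C\vartheta)\sigma_s,\qquad\|G\sT(d)\|\lesssim\vartheta\sigma_s,\qquad\|g_xh\|\lesssim n^\kappa\sigma_s^{1/2}\|h\|\quad(h\in E).
\end{equation}
We apply \eqref{mart} at the $O(\log n)$ times at which $\sigma_s$ doubles, and at $s=1$. All the bounds below then hold with overwhelming probability, uniformly up to the stopping time.

\medskip\noindent\textit{Step 1: the spectral gap.} Let $P^+$ and $P^-$ be the operators with kernels $|g_x(y)|^2$ and $g_x(y)^2$. They act on polynomials of degree at most $2k$, and $\|P^\pm\|\le(1+C\vartheta)\sigma_s$ by Schur's test. By \eqref{sde},
$$
\drm P^\pm=(P^\pm)^2\drm s+\mathcal E\,\drm s+\drm M.
$$
The kernel of $\mathcal E$ is symmetric and bounded by $2|g_x(y)||G\sT(d)g_x(y)|$, so $\|\mathcal E\|\lesssim\vartheta\sigma_s^2$. The coefficient of $\drm\xi_s(w)$ in $\drm M$ is a sum of two symmetric kernels of the form $Z_w(x,y)=g_x(y)g_x(w)g_y(w)$, up to signs and complex conjugations. We have
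$$
Z_wV(y)=g_y(w)B(y,w),\qquad B(y,w)=\int V(x)g_x(y)g_x(w)\drm x,
$$
with $B(y,\cdot)\in E$. The Ward identity gives $|\langle g_x,g_{x'}\rangle|^2\lesssim n^{-1}\eta_s^{-2}|g_x(x')|^2$, hence $\|B\|_{L^2}^2\lesssim n^{-2\delta}\sigma_s\|V\|^2$. By \eqref{apriori}, $\int\|Z_wV\|^2\drm w\lesssim\vartheta^2\sigma_s^2\|V\|^2$, and the same holds for $Z_w^*$. Thus $\|M_s\|\lesssim\vartheta\sigma_s\log n$.

The solution of $\CP_s'=\CP_s^2$ with the same initial value as $P^\pm$ is $\CP_s=\mu\CP(1-s\mu\CP)^{-1}$, where $\mu=|m|^2$ or $m^2$. It commutes with $\pi$, and $\|\CP_s\pi\|\lesssim1$ by Lemma \ref{lem:sph}. Writing $P^2-\CP_s^2=P(P-\CP_s)+(P-\CP_s)\CP_s$, we see that $y_s=\|(P^\pm-\CP_s)\pi\|$ satisfies
$$
y_s\le C\vartheta\sigma_s\log n+\int_0^s\big((1+C\vartheta)\sigma_r+C\big)y_r\,\drm r.
$$
Since $\exp\int_r^s\sigma=\sigma_s/\sigma_r$, Gronwall's lemma gives $y_s\lesssim\vartheta\sigma_s\log^2n$. Therefore
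\begin{equation}\label{gap}
\int\|P^\pm\pi\|\,\drm s\lesssim1.
\end{equation}

\noindent\textit{Step 2: the $L^4$ norm.} Let $q=\|g_x\|_{L^4}^4$. Initially $q\lesssim\log n$, and $q\lesssim n^{2\kappa}\sigma_s^2$ by \eqref{apriori}. The Itô correction in $\drm q$ is bounded by a constant times
$$
\langle|g_x|^2,P^+|g_x|^2\rangle\lesssim\sigma_s^3+\|P^+\pi\|\,q,
$$
as one sees by separating the mean of $|g_x|^2$. Let $h=\Pi_k(|g_x|^2\overline{g_x})$. By duality and \eqref{apriori}, $\|h\|\lesssim q^{1/2}n^\kappa\sigma_s^{1/2}\lesssim n^{2\kappa}\sigma_s^{3/2}$. The remaining drift is $4\Re(h\cdot G\sT(d)g_x)=O(n^{2\kappa}\vartheta\sigma_s^3)$. The quadratic variation has density at most $Cn^{-1}\|g_x\,Gh\|^2\lesssim n^{4\kappa}\vartheta^2\sigma_s^4$. Both terms contribute $O(\sigma_s^2)$ to $q$. Gronwall's lemma and \eqref{gap} give
$$
\sup_x\|g_x\|_{L^4}^4\lesssim\sigma_s^2\log n.
$$

\noindent\textit{Step 3: the bootstrap closes.} The martingale part of \eqref{sde} is now $O(\sigma_s^{1/2}\log^{3/2}n)$. The function $d=\pi d$ vanishes at $s=0$ and has drift $\pi P^-d$. By \eqref{gap}, $\|d\|\lesssim n^{-1/2}\sigma_s^{1/2}\log^{3/2}n$. The drift in \eqref{sde} is then at most $\sqrt n\|g_xg_y\|\|d\|\lesssim\sigma_s^{3/2}\log^2n$. Hence $\|g_x-me_x\|_{L^\infty}\lesssim\sigma_s^{1/2}\log^2n$, and the process is not stopped before $s=1$.

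\medskip\noindent\textit{Step 4: general vectors.} Let $z\in\CD'_C$. We may take $f$ real. We also stop when $|f\cdot(G-m)f|$ reaches $\Im m$. Until then $\|Gf\|^2\lesssim\sigma_s$ by the Ward identity. The process $Gf(x)$ has quadratic variation density $\|g_x\,Gf\|^2\lesssim n^{2\kappa}\sigma_s^2$ and drift $O(n^\kappa\sigma_s^{3/2})$. Thus
$$
\|(G-m)f\|_{L^\infty}\lesssim n^{2\kappa}\sigma_s^{1/2}.
$$
By \eqref{sogge}, the process $f\cdot Gf$ then has quadratic variation density $n^{-1}\|Gf\|_{L^4}^4\lesssim n^{-1/2}+n^{8\kappa-1}\sigma_s^2$, and its drift is $O(n^{\kappa-1/2}\sigma_s^{3/2})$. So $|f\cdot(G-m)f|\lesssim(n^{-1/4}+n^{4\kappa-1/2}\sigma_s^{1/2})\log n=o(\Im m)$, and again the process is not stopped.

\medskip\noindent\textit{Step 5: return to $z$.} Since $\kappa$ is arbitrary, we have found a random point $\zeta=\zeta_1$ such that
$$
|\zeta-z|\prec n^{-1/2},\qquad|\langle G(\zeta)\rangle-m|\prec n^{-1/2}\sigma^{1/2},\qquad\|G^\circ(\zeta)f\|_{L^\infty}\prec\sigma^{1/2}.
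$$
Here $f=e_x$ if $z\in\CD_C$, and $f$ is general if $z\in\CD'_C$. The resolvent and Ward identities give $|\langle G(z)\rangle-m|\prec n^{-1/2}\sigma$. Suppose that $\|G^\circ f\|_{L^\infty}\prec n^a\sigma^{1/2}$ on these domains for every $C$, which is trivial for $a=2$. By Harnack's inequality, $\Im m$ and $\sigma$ are essentially constant on the disc of radius $\frac12\Im z$ around $z$. Cauchy's estimate on this disc then gives the same bound at $z$ with $\max(a-\delta,0)$ in place of $a$, and a net makes it uniform. After finitely many steps $a=0$. The first claim follows by taking $f=e_x$, since $n^{-1/2}\sigma\lesssim n^{-\delta}\Im m$.
\end{proof}

\begin{corollary}\label{cor:edge}
For every $\delta>0$, we have $\|X\|\le2+n^{\delta-1/2}$ with overwhelming probability.
\end{corollary}

\begin{proof}
Write $\eta=\eta_0$ and let $(x_i,\psi_i)$ be the eigenvalues and real eigenvectors of $X$. Given large constants $C_0$ and $D$, choose a smooth nondecreasing $\phi$ with $|(\log\phi)'|\le1/\eta$, equal to $1$ below $2+C_0\eta$ and to $n^D$ above $x_*=2+C_0\eta+2D\eta\log n$. Gaussian integration by parts gives
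$$
\IE\sum_ix_i\phi(x_i)=\IE\sum_{i,j}\frac{\phi(x_i)-\phi(x_j)}{x_i-x_j}\,\frac1n\int\psi_i^2\psi_j^2.
$$
The divided difference is at most $(\phi(x_i)+\phi(x_j))/2\eta$. With $y=x_i-x_j$, it is therefore at most
$$
\frac{(\phi(x_i)-\phi(x_j))\,y+\frac12(\phi(x_i)+\phi(x_j))\,\eta}{y^2+\eta^2}.
$$
The double sum is thus bounded by $\sum_i\phi(x_i)\int\psi_i(x)^2(\Im G_{xx}-2\Re G_{xx})(x_i+i\eta)\,\drm x$. Lemma \ref{lem:free} and Proposition \ref{prop:ll} yield
$$
\IE\Big[\one_{\|X\|\le3}\sum_i\phi(x_i)F(x_i+i\eta)\Big]\lesssim1,\qquad F(z)=\Re(z+2m)-2\Im m.
$$
Since $z+2m=\sqrt{z^2-4}$, the bounded function $F(x+i\eta)$ is at least $\sqrt\eta$ for $2+C_0\eta\le x\le3$. Hence the probability that $\|X\|\le3$ and $\max x_i\ge x_*$ is $O(n^{2-D})$. We conclude since $D$ and $\delta$ are arbitrary and $-X$ has the law of $X$.
\end{proof}

\subsection{Delocalisation of all states}

Bounds on individual eigenvectors are not enough for Theorem \ref{thm:cluster}. We need to know that no linear combination of the eigenvectors in a spectral window concentrates on few coordinates.

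\begin{proposition}\label{prop:sparse}
Let $A$ be as in Theorem \ref{thm:cluster}. Let $|\lambda|\le2+\eta_0$, $\eta\in[\eta_0,1]$, $I=[\lambda-\eta,\lambda+\eta]$ and $\sigma=\sigma(\lambda+i\eta)$. Then
$$
\sup_{S\subset\Omega,\ |S|\le n/\sigma}\|\one_SA\one_I(X)\|^2\prec\sigma^{-1},\qquad\sup_{S\subset\Omega,\ |S|\le\sqrt n}\|\one_SA\one_I(X)\|^2\prec\eta.
$$
\end{proposition}

\begin{proof}
We may assume $\|A\|\le1$. Let $\ell=n/\sigma$ in the first case and $\ell=\sqrt n$ in the second. Let $K$ be the set of the vectors $A^*c$, where $\|c\|\le1$ and $c$ has at most $\ell$ nonzero coordinates, together with their conjugates. Call atoms the vectors $A^*\one_{\{\omega\}}$ and their conjugates. Then $K$ lies in the unit ball, and in $\sqrt\ell$ times the absolutely convex hull of the atoms. Set $\|B\|_K=\sup_{f,g\in K}|f\cdot Bg|$.

Let $z=\lambda+i\eta$, so that $\Im m\gtrsim\sqrt\eta$. We now follow the deterministic path \eqref{char} and write $G_s=(X_s-z_s)^{-1}$. By the Ward identity,
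\begin{equation}\label{wardK}
\sup_{f\in K}\|G_sf\|^2\le\|G_s\|_K/\eta_s.
\end{equation}
The quantities in the statement are thus at most $2\eta\|G_1\|_K$. It suffices to prove $\|G_1\|_K\prec1/\Im m$ in the first case and $\|G_1\|_K\prec1$ in the second.

Let $s_0=\frac1{25}$. Since $|z_{s_0}|\ge1-s_0$ and $\|X_{s_0}\|\le\frac35$, we have $\|G_{s_0}\|\le3$ with overwhelming probability. For $s\ge s_0$, $G_s$ has the law of $s^{-1/2}G(z_s/\sqrt s)$, and $m(z_s/\sqrt s)=\sqrt s\,m$. Hence $z_s/\sqrt s\in\CD'_C$ and Proposition \ref{prop:ll} applies to $G_s$.

Cut $[s_0,1]$ into $O(\log n)$ intervals on which $\sigma_s$ at most doubles. For $r<s$ in one of them, $s-r\lesssim1/\sigma_s$. If $\IE_r$ denotes conditioning on the past at time $r$, Itô's formula gives
\begin{equation}\label{step}
G_s-G_r=(G_s-\IE_rG_s)+\IE_r\int_r^sG_t(\CS(G_t)-m)G_t\,\drm t.
\end{equation}
By Proposition \ref{prop:ll} and \eqref{wardK}, the seminorm of the integrand is $\prec n^{-\delta}\sigma_t\|G_t\|_K$. By \eqref{pisier}, the moments of $\|G_s-\IE_rG_s\|_K$ are bounded by those of $C\sigma_s^{-1/2}\|G_sX'G_s\|_K$, where $X'$ is an independent copy of $X$.

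We bound this last quantity conditionally on $G_s$. Write $G_s=\langle G_s\rangle+B$. Then $|\langle G_s\rangle|\prec1$ and
$$
\alpha:=\max_{\phi\text{ atom}}\|B\phi\|_{L^\infty}\prec\sigma_s^{1/2},\qquad\rho:=\sup_{f\in K}\|Bf\|\prec1+(\|G_s\|_K/\eta_s)^{1/2}.
$$
Using either $\|X'\|\le3$, or the fact that $\phi\cdot X'B\phi'$ has variance at most $\alpha^2/n$ for atoms $\phi,\phi'$, we get
$$
\|X'B\|_K=\|BX'\|_K\prec\min(\rho,\ell\alpha n^{-1/2}).
$$
The Gaussian process $Bf\cdot X'Bg$ on $K\times K$ has increments with standard deviation at most $n^{-1/2}\rho\,(\|B(f-f')\|_{L^\infty}+\|B(g-g')\|_{L^\infty})$. We use Maurey's empirical method. Each $Bf$ is within $C\alpha(\ell\log n/j)^{1/2}$ in $L^\infty$ of an average of $j$ vectors chosen among $0$, $\pm2\sqrt\ell B\phi$ and $\pm2i\sqrt\ell B\phi$, and there are at most $n^{Cj}$ such averages. The metric entropy of $BK$ in $L^\infty$ at scale $t$ is therefore $O(\ell\alpha^2t^{-2}\log^2n)$. For $t\le\alpha/n$ we use instead the volume bound in dimension $2n$. Dudley's inequality and Gaussian concentration give $\|BX'B\|_K\prec(\ell/n)^{1/2}\alpha\rho$. Altogether,
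$$
\sigma_s^{-1/2}\|G_sX'G_s\|_K\prec1+\min(\sigma_s^{-1/2}\rho,\ell n^{-1/2})+(\ell/n)^{1/2}\rho.
$$
The right-hand side is $\prec1+(\Lambda\|G_s\|_K)^{1/2}$, where $\Lambda=1/\Im m$ in the first case because $\ell/n\le1/\sigma_s$, and $\Lambda=1$ in the second because $\eta_s\ge n^{-1/2}$.

Fix $p\geq1$ and let $\beta=\sup_{s\ge s_0}(\IE\|G_s\|_K^p)^{1/p}$. Exceptional events are harmless since $\|G_s\|\le\sqrt n$. Summing \eqref{step} over the intervals gives
$$
\beta\lesssim n^\eps\big(1+(\Lambda\beta)^{1/2}+n^{-\delta}\beta\big).
$$
Hence $\beta\lesssim n^{2\eps}\Lambda$ for all $p$ and small $\eps$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
Let $g$ be in the range of $\one_I(X)$. Separating the largest coordinates of $Ag$ from the others, Proposition \ref{prop:sparse} provides two decompositions $Ag=a+b$, with respectively
\begin{equation}\label{static}
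\|a\|_{\ell^2}^2\prec\sigma^{-1}\|g\|^2,\ \ \|b\|_{\ell^\infty}^2\prec n^{-1}\|g\|^2\qquad\text{and}\qquad\|a\|_{\ell^2}^2\prec\eta\|g\|^2,\ \ \|b\|_{\ell^\infty}^2\prec\eta n^{-1/2}\|g\|^2.
\end{equation}
These hold simultaneously for all such $g$ and for the polynomially many intervals used below.

By Corollary \ref{cor:edge}, the spectrum lies in $[-2-\eta_0,2+\eta_0]$. Split this set dyadically according to the distance to $\pm2$. We obtain $O(\log n)$ intervals, each of length $O(\gamma)$ for some $\gamma=2^j\eta_0\le1$, on which $\Im m(\lambda+i\eta)\gtrsim\sqrt\gamma$ for $\eta_0\le\eta\le\gamma$. It suffices to treat a unit vector $g$ spectrally supported in one of them.

For $\eta=2^j\eta_0\le\gamma$, partition this interval into $O(\gamma/\eta)$ intervals $I_i$ of length at most $\eta$. Apply the first decomposition \eqref{static} to $y_i(t)=Ae^{itW_k}\one_{I_i}(X)g$ at each $t\in\IR$. The function $y_i$ has time frequencies in $\sqrt nI_i$. Convolve both of its pieces with a kernel, bounded in $L^1$, whose Fourier transform equals one on $\sqrt nI_i$ and is supported within distance $\sqrt n\eta\ge1$ of it. This preserves the decomposition and its bounds, and the new pieces have frequency supports with bounded overlap. We sum the first pieces by almost orthogonality in time and the second by the Cauchy--Schwarz inequality. This gives $Ae^{itW_k}g=a^\eta+b^\eta$ on $[0,1]$ with
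$$
\|a^\eta\|_{L^2\ell^2}^2\prec\frac\eta{\sqrt\gamma},\qquad\|b^\eta\|_{L^\infty\ell^\infty}^2\prec\frac\gamma{n\eta}.
$$
In the same way, the second decomposition \eqref{static} with $\eta=\eta_0$ gives $Ae^{itW_k}g=a+b$ with
$$
\|a\|_{L^2\ell^2}^2\prec\eta_0,\qquad\|b\|_{L^\infty\ell^\infty}^2\prec\frac{n^\delta\gamma}{n\eta_0}.
$$
Now write $b=(b-b^{\eta_0})+\sum_{\eta<\gamma}(b^\eta-b^{2\eta})+b^\gamma$. Each difference of $b$'s is also a difference of $a$'s, so it has both an $L^2\ell^2$ and an $L^\infty\ell^\infty$ bound. The fourth power of its $L^4\ell^4$ norm is thus $\prec n^{\delta-1}$. The same holds for $b^\gamma$ since $|\Omega|\lesssim n$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Strichartz inequalities for the stochastic Schrödinger equation}

\subsection{Strichartz inequalities for the Schrödinger group}

\begin{theorem}\label{thm:str}
Almost surely, for every $\eps>0$, all dyadic $M\le N$ and all $u_0,v_0\in L^2$,
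\begin{equation}\label{bil}
\big\|e^{itH}\Delta_Nu_0\;e^{itH}\Delta_Mv_0\big\|_{L^2([0,1]\times\IS^2)}\lesssim M^{\frac18+\eps}\|u_0\|\|v_0\|.
\end{equation}
In particular, $\|e^{itH}u_0\|_{L^4([0,1]\times\IS^2)}\lesssim\|u_0\|_{\CH^{1/16+\eps}}$.
\end{theorem}

We may assume throughout that $N$ is large. We start with two deterministic Lemmas. Given an axis, let $\theta$ be the latitude and $\varphi$ the longitude, and let $U=\{|\theta|\le\frac1{10}\}$. For $p=(k,m)\in\IZ^2$ with $N\le k<2N$ and $|m|\le\frac45k$, set $\omega_p=\frac1N(k+\frac12,m)$. For $\omega=(\kappa,\mu)$ and a choice of sign, define
$$
S(\theta,\omega)=\pm\int_0^\theta\Big(\kappa^2-\frac{\mu^2}{\cos^2\theta'}\Big)^{1/2}\drm\theta',\qquad\Phi_p=t\lambda_k+m\varphi+NS(\theta,\omega_p).
$$
A \emph{wave} with coefficients $c$ and amplitude $\mathsf a$ is a sum $w=\sum_pc_p\,\mathsf a(\theta,\omega_p)e^{i\Phi_p}$.

\begin{lemma}\label{lem:wkb}
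There are finitely many choices $\iota$ of an axis and a sign, smooth amplitudes, and uniformly bounded linear maps $E_k\ni g_k\mapsto(c^\iota_{k,m})_m\in\ell^2$, such that the corresponding waves satisfy
$$
\Big|\sum_{N\le k<2N}e^{it\lambda_k}g_k\Big|\lesssim\sum_\iota\one_{|\theta|\le1/20}\,|w^\iota|+\Big(\sum_k\|g_k\|^2\Big)^{1/2}.
$$
\end{lemma}

\begin{proof}
Each point has a neighbourhood contained in $\{|\theta|\le\frac1{20}\}$ for two orthogonal axes. Let $J_1,J_2$ be the angular momenta about these axes, and $P_i=\one(|J_i|\le\frac45k)$ on $E_k$. Since $J_1^2+J_2^2\le\lambda_k$, we have $P_1+P_2\ge\frac25$. Write $g_k=\sum_iP_i(P_1+P_2)^{-1}g_k$ and expand each term in the harmonics $Y_k^m$ for its axis. We have $Y_k^m=e^{im\varphi}(\cos\theta)^{-1/2}y(\theta)$ with
$$
y''+\Big(\big(k+\tfrac12\big)^2-\frac{m^2-\frac14}{\cos^2\theta}\Big)y=0.
$$
There is no turning point near $U$, so the Liouville--Green approximation gives $y=\sum_\pm\alpha_\pm|\partial_\theta S|^{-1/2}e^{iNS}+O(N^{-1})$ on $U$. The constants $\alpha_\pm(k,m)$ are bounded because $Y_k^m$ is normalised, and we absorb them into the coefficients. The $O(N^2)$ errors are summed by the Cauchy--Schwarz inequality.
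\end{proof}

Partition $\IZ$ into intervals $I$ of a fixed dyadic length $\ell\simeq\sqrt N$, and set
$$
x_{k,I}=\Big\|\sum_{m\in I}c_{k,m}e^{imy}\Big\|_{L^4(\IT)}.
$$
Let $A_kg_k$ be the list of the values of these trigonometric polynomials at $4\ell$ equally spaced points, divided by $\sqrt{4\ell}$, for all $I$ and $\iota$. The quadrature is exact for their $L^2$ and $L^4$ norms. So $A_k$ satisfies the assumptions of Theorem \ref{thm:cluster}, and any decomposition $A_kg_k=a_k+b_k$ gives
\begin{equation}\label{xab}
x_{k,I}^2\lesssim N^{1/4}\big(\|a_{k,I}\|_{\ell^2}^2+\|b_{k,I}\|_{\ell^4}^2\big),\qquad\sum_Ix_{k,I}^2\lesssim N^{1/4}\|a_k\|_{\ell^2}^2+N^{1/2}\|b_k\|_{\ell^4}^2,
\end{equation}
where $a_{k,I}$ and $b_{k,I}$ denote the entries belonging to $I$.

\begin{lemma}\label{lem:dec}
Let $w$ be a wave whose coefficients are supported in a square of side $O(N/r)$, $r\ge1$, and whose amplitude satisfies $|\partial_\omega^\gamma\mathsf a|\lesssim r^{|\gamma|}$. For an interval $J$ of length $T\in[1/N,1]$,
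$$
\|w\|_{L^4(J\times U)}^2\lesssim N^\eps T^{1/4}\sum_{k,I}x_{k,I}^2.
$$
If a single value of $k$ occurs, $T^{1/4}$ can be replaced by $T^{1/2}$.
\end{lemma}

\begin{proof}
Expanding the amplitude in a Fourier series in $\omega$ bounds $|w|$ pointwise by a fixed summable combination of moduli of waves with amplitude one and modulated coefficients $e^{ip\cdot\nu}c_p$. Modulations do not change $x_{k,I}$, so we take $\mathsf a=1$. For $z=(z_1,\theta,\varphi)\in Z=[0,1]\times U$, set
$$
\phi(z,\omega)=z_1\kappa^2+\mu\varphi+S(\theta,\omega),\qquad\mathcal E_\tau c=\sum_{\omega_p\in\tau}c_pe^{iN\phi(z,\omega_p)},
$$
and let $\mathcal Ec$ be the full sum. We claim that, with $\square$ ranging over the squares $I'\times I$,
\begin{equation}\label{vdec}
\|\mathcal Ec\|_{L^4(Z)}^2\lesssim N^\eps\sum_\square\Big\|\sum_{p\in\square}c_pe^{ip\cdot y}\Big\|_{L^4(\IT^2)}^2.
\end{equation}
We derive this from the Bourgain--Demeter theorem \cite{BD} by the iteration of \cite{PS,BHS}. The theorem states that a function on $\IR^3$ with spectrum within $R^{-1}$ of a compact piece of an elliptic paraboloid satisfies $\|f\|_{L^4}^2\lesssim R^\eps\sum\|f_{\tau'}\|_{L^4}^2$, for caps $\tau'$ of size $R^{-1/2}$.

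Let $\tau$ be a small square of side $\rho\ge N^{2\eps-1/2}$ and centre $\omega_0$. Use $(y,\theta)$, with $y=\nabla_\omega\phi(z,\omega_0)$, as new coordinates $z$. Then $\partial_z^2(\phi(z,\omega)-\phi(z,\omega_0))=O(|\omega-\omega_0|^2)$. Cover $Z$ by balls $B$ of radius $N^{-1/2-\eps}/\rho$. On $N^\eps B$, the function $N(\phi(z,\omega)-\phi(z,\omega_0))$ differs from its affine approximation in $z$ by a remainder whose $\omega$-derivatives of order $j$ are $O(\rho^{-j})$ on $\tau$. By Fourier series as above, this remainder can be removed or restored at the cost of modulations, with weights independent of $B$. The frequencies $\nabla_z\phi(z_B,\omega)$ lie on a linear image of the paraboloid
$$
\partial_{z_1}\phi=(\partial_\theta\phi)^2+(\partial_\varphi\phi)^2/\cos^2\theta_B.
$$
We remove the remainder, multiply by a Schwartz function adapted to $B$ with compact spectrum, and decouple. We then restore the remainder on $N^\eps B$ and sum over $B$ with Minkowski's inequality. This gives
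$$
\|\mathcal E_\tau c\|_{L^4(Z)}^2\lesssim N^{C\eps}\sup_\nu\sum_{\tau'\subset\tau}\|\mathcal E_{\tau'}(e^{ip\cdot\nu}c)\|_{L^4(Z')}^2+N^{-100}\|c\|^2,
$$
where $Z'$ is a slight enlargement of $Z$ and $\tau'$ has side $\simeq(N^{\eps-1/2}\rho)^{1/2}$. After $O(\log\frac1\eps)$ steps the side is $O(N^{2\eps-1/2})$, and the triangle inequality reduces to single squares $\square$. On such a square, $N\phi(z,\omega_p)$ is the sum of $p\cdot y$, a function of $z$, and a removable remainder. Modulations are translations on $\IT^2$, so \eqref{vdec} follows.

Apply \eqref{vdec} with $t=t_0+z_1/N$ and coefficients $e^{it_0\lambda_k}c_p$, and integrate in $t_0$ over an interval $J'$ of length $O(T)$. By Minkowski's inequality, it remains to show that
$$
\int_{J'}\int_\IT\Big|\sum_k\alpha_ke^{i(t_0\lambda_k+ky_1)}\Big|^4\drm y_1\drm t_0\lesssim T^{1/2}\Big(\sum_k|\alpha_k|^2\Big)^2.
$$
This holds because there are $O(T^{-1/2})$ pairs $(k_1,k_2)$ with a given sum and with $\lambda_{k_1}+\lambda_{k_2}$ in a given interval of length $1/T$. For a single $k$ the left-hand side is $O(T|\alpha_k|^4)$.
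\end{proof}

We now fix a realisation of the noise. By the Borel--Cantelli lemma, we may assume that for all large $k$ we have $\|W_k\|\le3\sqrt n$, that Theorem \ref{thm:cluster} holds for $A_k$, and that Proposition \ref{prop:eq} holds for the elements of degree $1\le j\le k$ of a fixed real orthogonal basis of spherical harmonics, normalised in $L^\infty$.

\begin{proposition}\label{prop:D}
For $g\in E_k$, we have $\|e^{itW_k}g\|_{L^4([0,1]\times\IS^2)}\lesssim k^\eps\|g\|$. Let $\sqrt N\le M\le N$, and let $u=e^{itD}u_0$ and $v=e^{itD}v_0$, where $u_0$ and $v_0$ are unit vectors with degrees in $[N,2N)$ and $[M,2M)$. Then
$$
\|u\|_{L^4([0,1]\times\IS^2)}\lesssim N^{1/16+\eps},\qquad\|uv\|_{L^2([0,1]\times\IS^2)}\lesssim N^\eps M^{1/8}.
$$
\end{proposition}

\begin{proof}
Apply Lemmas \ref{lem:wkb} and \ref{lem:dec} with a single $k$, and use \eqref{xab} both for the trivial decomposition and for that of Theorem \ref{thm:cluster}. We get
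$$
\|e^{itW_k}g\|_{L^4(\IS^2)}\lesssim N^\eps\big(\|g\|+N^{1/8}\|g\|^{1/2}\|a(t)\|_{\ell^2}^{1/2}+N^{1/4}\|b(t)\|_{\ell^4}\big),
$$
which gives the first claim.

Let $V=|v|^2$ and let $J$ be an interval of length $T\simeq N^{-1/2}$, with $T\geq1/M$. Write $\|V\|_J=\|V\|_{L^2(2J\times\IS^2)}$. The two Lemmas at frequency $M$, with the trivial decomposition in \eqref{xab}, bound the squared $L^4$ norm on $2J$ of a normalised free solution by $N^\eps M^{1/4}T^{1/4}$. Since $T\|W_j\|\lesssim1$, Duhamel's formula gives
\begin{equation}\label{short}
\|V\|_J\lesssim N^\eps M^{1/4}N^{-1/8}.
\end{equation}
We claim that for any free solution $F=\sum_{N\le k<2N}e^{it\lambda_k}g_k$ and any decompositions $A_kg_k=a_k+b_k$,
\begin{equation}\label{frozen}
\int_J\int V|F|^2\lesssim N^\eps\|V\|_J\sum_k\big(N^{1/8}\|a_k\|_{\ell^2}^2+M^{1/8}N^{1/4}\|b_k\|_{\ell^4}^2\big)+T\sum_k\|g_k\|^2.
\end{equation}
Hölder's inequality would give this with $N^{1/8}$ in place of $M^{1/8}$. The improvement comes from velocity averaging.

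\medskip\noindent\textit{Step 1: orthogonality.} By Lemma \ref{lem:wkb}, it suffices to bound $\int\chi V|w|^2\drm t\drm\theta\drm\varphi$ for one wave $w$, where $\chi(t,\theta)\ge0$ is a smooth cutoff adapted to $2J\times U$. Let $r$ be a dyadic number comparable to a large constant times $(N/M)^{1/2}$. Partition the indices $p$ into squares $R$ of side $N/r$, which are unions of squares $\square$, and write $w=\sum w_R$. The function $V$ has frequencies $O(M)$ in $\varphi$ and $O(M^2)$ in $t$. As $M\lesssim N/r$, only squares at distance $O(N/r)$ interact, up to errors $O(N^{-100})$. We are left with $\sum_R\int\chi V|w_R|^2$. Split $V=V_{\rm lo}+V_{\rm hi}$ with $V_{\rm lo}=P_{\le N^\eps r^2}V$.

\medskip\noindent\textit{Step 2: low frequencies.} A product of harmonics of degrees $j$ and $j'$ has no component of degree less than $|j-j'|$. So $V_{\rm lo}$ has time frequencies $O(MN^\eps r^2)=O(N^{1+\eps})$, and only degrees with $|k-k'|\lesssim N^\eps$ interact in $|w_R|^2$. By Hölder's inequality and the last statement of Lemma \ref{lem:dec}, the contribution of $V_{\rm lo}$ is $O(N^\eps\|V\|_JT^{1/2}\sum x_{k,I}^2)$. By \eqref{xab}, this is bounded by the right-hand side of \eqref{frozen}.

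\medskip\noindent\textit{Step 3: high frequencies.} Let $\nabla=(\partial_\theta,\partial_\varphi)$, and let $\omega_R=(\kappa_R,\mu_R)$ correspond to the centre of $R$. Differentiating the phases gives
$$
-i\partial_tw_R=-\Big(\partial_\theta^2+\frac{\partial_\varphi^2}{\cos^2\theta}\Big)w_R+Nw_R',\qquad\nabla w_R=iN\big(\partial_\theta S(\theta,\omega_R),\mu_R\big)w_R+\frac Nrw_R''.
$$
Here $w_R'$ and $w_R''$ are waves with the same coefficients as $w_R$, to which Lemma \ref{lem:dec} applies. Take a smooth partition of unity $\chi_i(\theta)$ on intervals of length $\simeq1/r$ with centres $\theta_i$, and set
$$
f_{R,i}=\chi\chi_i|w_R|^2,\qquad\mathsf v_{R,i}=\big(\partial_\theta S(\theta_i,\omega_R),\mu_R/\cos^2\theta_i\big).
$$
The local conservation of mass takes the form
$$
(N^{-1}\partial_t-2\mathsf v_{R,i}\cdot\nabla)f_{R,i}=r^{-1}\operatorname{div}f'_{R,i}+rf''_{R,i},
$$
where $f,f',f''$ are supported in $\operatorname{supp}\chi\chi_i$ and are $O(|w_R|^2+|w_R'|^2+|w_R''|^2)$. Take Fourier transforms on $\IR\times\IR\times\IT$, with dual variables $(\tau,\zeta)$. For $|\zeta|\ge r^2$,
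$$
|\widehat f_{R,i}|\lesssim\varpi_{R,i}\big(|\widehat f_{R,i}|+|\widehat{f'}_{R,i}|+|\widehat{f''}_{R,i}|\big),\qquad\varpi_{R,i}=\Big(1+r\frac{|\tau/N-2\mathsf v_{R,i}\cdot\zeta|}{|\zeta|}\Big)^{-1}.
$$
Let $V_i=\one_{2J}\widetilde\chi_iV_{\rm hi}$, where $\widetilde\chi_i$ is a similar cutoff equal to one on the support of $\chi_i$. For $|\zeta|\le r^2$, the function $\widetilde\chi_ie^{i\zeta\cdot(\theta,\varphi)}$ has $\CH^j$ norm $O(r^{2j})$ for every $j$. Hence $\widehat V_i$ is negligible there. Set $\gamma_R^2=\sum_i\|\varpi_{R,i}\widehat V_i\|_{L^2}^2$, so that $\gamma_R\lesssim\|V\|_J$. By Plancherel's theorem and Lemma \ref{lem:dec}, the contribution of $V_{\rm hi}$ is at most
\begin{equation}\label{hi}
CN^\eps T^{1/4}\sum_R\gamma_R\sum_{\{k\}\times I\subset R}x_{k,I}^2.
\end{equation}
Fix $k$, and let $R$ range over the squares containing this degree. For each $i$, the points $\mathsf v_{R,i}$ are $r^{-1}$-separated on an ellipse. A strip of width $2^j/r$ contains $O((2^jr)^{1/2})$ of them, so $\sum_R\varpi_{R,i}^2\lesssim r^{1/2}$ and $\sum_R\gamma_R^2\lesssim r^{1/2}\|V\|_J^2$. Each $R$ contains $O(\sqrt N/r)$ intervals $I$, and the Cauchy--Schwarz inequality gives
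$$
\sum_R\gamma_R\sum_{I:\,\{k\}\times I\subset R}\|b_{k,I}\|_{\ell^4}^2\lesssim N^{1/4}r^{-1/4}\|V\|_J\|b_k\|_{\ell^4}^2.
$$
We insert this and \eqref{xab} in \eqref{hi}. Since $r^{-1/4}\simeq(M/N)^{1/8}$, this proves \eqref{frozen}.

\medskip\noindent\textit{Step 4: summation in time.} Write $u(t)=F(t,t)$, where $F(t,t')=\sum_ke^{it\lambda_k}e^{it'W_k}\Pi_ku_0$. For $t\in J$,
$$
|u(t)|^2\lesssim\frac1T\int_J\big(|F(t,t')|^2+|T\partial_{t'}F(t,t')|^2\big)\drm t'.
$$
The second term has the same form as the first, because $T\|W_k\|\lesssim1$. Apply \eqref{frozen} for each $t'$ with the decompositions of Theorem \ref{thm:cluster}, and sum over a partition of $[0,1]$ into intervals $J$. We get
$$
\|uv\|_{L^2}^2\lesssim N^\eps\Big(1+N^{1/8}T^{-1}N^{-1/2}\sup_J\|V\|_J+M^{1/8}N^{1/4}T^{-1/2}N^{-1/2}\Big(\sum_J\|V\|_J^2\Big)^{1/2}\Big).
$$
Let $C_M<\infty$ be the best constant in the $L^4$ inequality for $e^{itD}$ on degrees in $[M,2M)$. By \eqref{short},
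$$
\|uv\|_{L^2}^2\lesssim N^\eps(M^{1/4}+M^{1/8}C_M^2).
$$
Taking $M=N$ and $u=v$ gives $C_N\lesssim N^{1/16+\eps}$, and the bilinear bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:str}]
Let $u=e^{itH}\Delta_Nu_0$ and $v=e^{itH}\Delta_Mv_0$, with $u_0,v_0$ of norm one. By \eqref{conj},
\begin{equation}\label{duh}
\|(\partial_t-iD)U_Nu\|\lesssim N^\eps,\qquad\|u-U_Nu\|\lesssim N^{\eps-1/2},\qquad\|u-U_Nu\|_{L^4(\IS^2)}\lesssim N^\eps
\end{equation}
at all times, and similarly for $v$. By Duhamel's formula, Proposition \ref{prop:D} applies to $U_Nu$ and $U_Mv$ with a loss of $N^\eps$. This gives $\|u\|_{L^4}\lesssim N^{1/16+\eps}$ and $\|Q_ku\|_{L^4}\lesssim N^\eps\|Q_ku_0\|$ on every unit time interval. The linear inequality follows by summing over $N$ with \eqref{domain}. We prove \eqref{bil} in three ranges, with a small absolute constant $c>0$.

\medskip\noindent\textit{The case $M\ge\sqrt N$.} We use Proposition \ref{prop:D} for $U_Nu\,U_Mv$ and Hölder's inequality for the other terms, since $N^{1/16}\le M^{1/8}$.

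\medskip\noindent\textit{The case $N^c\le M\le\sqrt N$.} The products $vQ_ku$ have time frequencies in the intervals $[k^2,(k+1)^2+4N]$, which have bounded overlap. With a Schwartz weight in time with compact spectrum, orthogonality and Hölder's inequality give $\|uv\|_{L^2}\lesssim N^\eps M^{1/16}$. In these first two cases $N^\eps\le M^{\eps/c}$.

\medskip\noindent\textit{The case $M\le N^c$.} Let $J$ be an interval of length $T\simeq N^{-1/4}$, and let $Y$ be one of the basis harmonics, of degree between $1$ and $N$. We claim that
\begin{equation}\label{avg}
\Big|\frac1T\int_J\int Y|u|^2\Big|\lesssim N^{-1/300}.
\end{equation}
By \eqref{duh}, we can replace $u$ on $J$ by a solution for $D$ with degrees in $[N,2N)$, with an error $O(N^{\eps-1/4})$. It remains to bound the norm of $T^{-1}\int_Je^{-itD}Ye^{itD}\drm t$ on these degrees. Its block between two spectral intervals of $D$ at distance $d$ has norm $O(1/(Td))$. The blocks between different degrees thus contribute $O(\log N/(TN))$. Cut the spectrum of each $W_k$ into $O(N^{1/100})$ intervals of length $\frac12n^{1/2-1/100}$. Nonadjacent intervals contribute $O(N^{3/100-1/4})$. Equal or adjacent intervals contribute $O(N^{-1/300})$ by Proposition \ref{prop:eq}. This proves \eqref{avg}.

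By \eqref{domain}, $V=|v|^2$ satisfies $\|V\|_{\CC^{1/2}}\lesssim M^4$ and $\|\partial_tV\|_{L^\infty}\lesssim M^6$. On $J$, it is therefore within $O(1)$ in $L^\infty$ of a time-independent polynomial of degree $M^8$, with mean at most one and with coefficients whose moduli sum to $O(M^C)$. If $c$ is small, \eqref{avg} gives $\int_J\int V|u|^2\lesssim T$. Hence $\|uv\|_{L^2}\lesssim1$.
\end{proof}

\subsection{Local well-posedness for the cubic equation}

We use Bourgain spaces adapted to $H$, with norm
$$
\|u\|_{X^{s,b}}=\|e^{-itH}H^{s/2}u\|_{\CH^b(\IR,L^2)},
$$
and their restrictions $X_T^{s,b}$ to $[-T,T]$.

\begin{theorem}\label{thm:lwp}
Almost surely, for every $s\in(\frac18,1)$ there is $b>\frac12$ with the following property. For every $R>0$ there is $T>0$ such that, whenever $\|u_0\|_{\CH^s}<R$, equation \eqref{NLS} has a unique mild solution $u\in X_T^{s,b}\subset C([-T,T],\CH^s)$ with $u(0)=u_0$. The map $u_0\mapsto u$ is Lipschitz and real analytic.
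\end{theorem}

\begin{proof}
We follow \cite{BGT3}, with an additional argument because products of eigenfunctions of $H$ are not spectrally localised. It suffices to find $b'<\frac12$ such that
\begin{equation}\label{tri}
\Big|\iint\overline{u_0}u_1\overline{u_2}u_3\Big|\lesssim\|u_0\|_{X^{-s,b'}}\prod_{i=1}^3\|u_i\|_{X^{s,b'}}.
\end{equation}
Indeed, for $\frac12<b<1-b'$, the Duhamel term is then a trilinear map on $X_T^{s,b}$ of norm $O(T^{1-b-b'})$, and the contraction principle concludes.

Writing elements of $X^{0,b}$ as superpositions of modulated linear solutions, \eqref{bil} extends to $X^{0,b}$ for every $b>\frac12$. It also holds for $b=\frac14$ with the constant $M^2$, by \eqref{domain} and the embedding $X^{0,1/4}\subset L^4L^2$. By interpolation, for every $\eps>0$ there is $b'\in(\frac14,\frac12)$ such that
\begin{equation}\label{bilX}
\|\Delta_Nu\,\Delta_Mv\|_{L^2(\IR\times\IS^2)}\lesssim\min(M,N)^{1/8+\eps}\|u\|_{X^{0,b'}}\|v\|_{X^{0,b'}}.
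\end{equation}
Let $u_i=\Delta_{N_i}u_i$ have norm one in $X^{0,b'}$. The conjugations play no role, so assume $N_1\ge N_2\ge N_3$. If $N_0\le64N_1$, we pair $u_0$ with $u_2$ and $u_1$ with $u_3$. By \eqref{bilX}, the integral is $O((N_2N_3)^{1/8+\eps})$. With the weight $(N_0/N_1)^s(N_2N_3)^{-s}$, these terms are summed by Schur's test.

Suppose that $N_0>64N_1$. Let $S_K$ be a smooth spectral multiplier of $L$, equal to one on degrees at most $K$ and to zero above $2K$. For $K\ge4N$, we have
$$
\|(1-S_K)\Delta_N\|_{L^2\to L^\infty}\lesssim K^\eps.
$$
This follows from \eqref{tails} and Bernstein's inequality for degrees up to $K^{10}$, and from \eqref{domain} above. Taking $K=4N_i$ and using \eqref{bilX} with Bernstein's inequality, we get $\|u_i\|_{L^4L^\infty}\lesssim N_i^{9/16+\eps}$. Now let $S=S_{N_0/16}$ and expand $u_i=Su_i+(1-S)u_i$ for $i=1,2,3$. In the term containing $Su_1Su_2Su_3$, we may replace $u_0$ by $P_{\le N_0/2}u_0$. By \eqref{tails}, every term then has a factor of norm $O(N_0^{\eps-1})$ in $L^4L^2$. We put in $L^4L^2$ the remaining factor of highest frequency, and the two others in $L^4L^\infty$. Including the weights, we obtain
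$$
N_0^{s-1+\eps}(N_1N_2)^{9/16}(N_1N_2N_3)^{-s}\lesssim N_0^{\max(\frac18-s,\,s-1)+\eps}.
$$
The exponent is negative for small $\eps$, which proves \eqref{tri}.
\end{proof}

\subsection{Optimality}

\begin{theorem}\label{thm:opt}
Almost surely, the following holds for every $T>0$. For $s<\frac1{16}$, the group $e^{itH}$ is not bounded from $\CH^s$ to $L^4([0,T]\times\IS^2)$. For $0\le s<\frac18$, the cubic term
$$
\mathcal N(u_0)=\int_0^Te^{-itH}\big(|e^{itH}u_0|^2e^{itH}u_0\big)\drm t
$$
of the Picard expansion satisfies no bound $\|\mathcal N(u_0)\|_{\CH^s}\lesssim\|u_0\|_{\CH^s}^3$. In particular, the flow of Theorem \ref{thm:lwp} has no extension to $\CH^s$ of class $C^3$ at the origin.
\end{theorem}

\begin{proof}
Let $Y_k^k=\alpha_k(\cos\theta)^ke^{ik\varphi}$ be the normalised highest weight harmonics, with $\alpha_k\simeq k^{1/4}$. For dyadic $N$ and $K=\lfloor N^{1/4}\rfloor$, set
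$$
u_0=K^{-1/2}\sum_{0\le j<K}Y_{N+j}^{N+j}.
$$
We have $\lambda_{N+j}=\lambda_N+(2N+1)j+j^2$. For a small $c>0$ and $0\le t\le cN^{-1/2}$, the terms of $e^{itL}u_0$ are thus in phase on
$$
B_t=\big\{|\theta|\le N^{-1/2},\ |\varphi+(2N+1)t|\le c/K\big\}.
$$
This set has measure $\simeq N^{-3/4}$, and $\|e^{itL}u_0\|_{L^2(B_t)}\ge c_1>0$.

For $N'\ne N$ we have $U_{N'}^*u_0=0$. By \eqref{conj}, it follows that $\|\Delta_{N'}u_0\|\lesssim\max(N,N')^{\eps-1/2}$, so $\Delta_Nu_0=u_0+o(1)$ in $L^2$. Using \eqref{conj} again and $\|W_k\|\lesssim\sqrt N$, we get
$$
\|e^{itH}u_0-e^{itL}u_0\|\le o(1)+Ct\sqrt N.
$$
Hence $\|e^{itH}u_0\|_{L^2(B_t)}\ge c_1/2$ for $0\le t\le c_2N^{-1/2}$. By Hölder's inequality,
$$
\langle\mathcal N(u_0),u_0\rangle=\|e^{itH}u_0\|_{L^4([0,T]\times\IS^2)}^4\gtrsim N^{3/4}N^{-1/2}=N^{1/4}.
$$
Since $\|u_0\|_{\CH^{\pm s}}\simeq N^{\pm s}$, the Strichartz inequality requires $4s\ge\frac14$, and the bound on $\mathcal N$ requires $2s\ge\frac14$.
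\end{proof}

\end{document}
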